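\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\br}{\mathbf R}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\op}{\operatorname{Op}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\mn}[1]{\Vert#1\Vert}
\newcommand{\w}[1]{\langle #1\rangle}
\newcommand{\wt}{\widetilde}
\newcommand{\ol}{\overline}
\newcommand{\ve}{\varepsilon}

\begin{document}

\title{The Nirenberg--Treves conjecture for nonlinear equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

The subject of this paper is the local solvability of a fully nonlinear pseudo-differential equation
\begin{equation}\label{eq}
F(u)=\Phi(x,A_1u,\dots,A_Nu)=g,
\end{equation}
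where $A_\nu\in\Psi^m_{cl}(\br^n)$, $m\ge0$, and $\Phi(x,z)$ is smooth. We assume either that $\Phi$ is holomorphic in $z$, or that $\Phi$, $u$ and $g$ are real and the $A_\nu$ preserve real functions. The question is local, so we let $\Phi$ vanish for large $|x|$, let the $A_\nu$ have compactly supported kernels, and take $u$ in the Fr\'echet space $H^\infty=\bigcap_sH^s(\br^n)$. The linearization
\[
P_u=\sum_\nu\partial_{z_\nu}\Phi(x,A_1u,\dots,A_Nu)A_\nu
\]
is a classical operator, with principal symbol $p_u$. We work near a function $u_0$ and a point $x_0$ where it is of principal type, in the sense that
\begin{equation}\label{pt}
p_{u_0}(x_0,\xi)=0,\quad\xi\ne0\implies\partial_\xi p_{u_0}(x_0,\xi)\ne0.
\end{equation}

For linear equations, Nirenberg and Treves \cite{nt} conjectured that solvability is decided by condition $(\Psi)$: for no smooth $e\ne0$ does $\im(ep)$ pass from negative to positive values along an oriented null bicharacteristic of $\re(ep)$. For differential operators this becomes condition $(P)$, which excludes both changes of sign. Necessity is due to Moyer and H\"ormander \cite[Corollary~26.4.8]{ho}. Sufficiency was proved under $(P)$ by Beals and Fefferman \cite{bf}, and with smooth solutions by H\"ormander \cite{ho78}. Dencker \cite{de} proved it under $(\Psi)$ with a loss of two derivatives, and Lerner \cite{ln06} reduced the loss to $3/2$. The loss cannot in general be one \cite{ln94}. In \cite{de} and \cite{ln06}, the neighborhood where the equation is solved depends on the Sobolev index.

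Much less is known about nonlinear equations. Complex semilinear differential equations were studied by Dehman \cite{dh}, and under $(P)$ by Hounie and Santiago \cite{hs}. When the principal symbol is real, Goodman and Yang \cite{gy} treated fully nonlinear differential equations, and Dencker \cite{de24} recently treated quasilinear pseudo-differential equations. In the other direction, Egorov asked for nonlinear analogues of the linear necessary conditions, see \cite{po}.

We shall prove the nonlinear form of the conjecture, with smooth solutions. Let $\mn u_{(s)}$ be the norm in $H^s(\br^n)$, let $\mn u=\mn u_{(0)}$, and let $|g|_s$ be the norm in $H^s(V)$ when $V$ is a ball.

\begin{thm}\label{main}
If \eqref{pt} holds, then the following are equivalent.
\begin{enumerate}
\item[(i)] There is a neighborhood of $x_0$ over which $p_u$ satisfies condition $(\Psi)$ for all $u$ in a neighborhood of $u_0$ in $H^\infty$.
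\item[(ii)] There are a ball $V$ centered at $x_0$ and a neighborhood $\mathcal U$ of $u_0$ with the following property. For every $u_1\in\mathcal U$ and every $s$ there exist $l$, $C$ and $\ve>0$ such that, if $g\in C^\infty(\ol V)$ and $|g-F(u_1)|_l\le\ve$, then $F(u)=g$ in $V$ for some $u\in H^\infty$ with
\begin{equation}\label{lip}
\mn{u-u_1}_{(s)}\le C|g-F(u_1)|_l.
\end{equation}
\end{enumerate}
\end{thm}

The theorem applies to $Pu+\Phi(x,(\partial^\alpha u)_{|\alpha|<m})$ for any principal type operator $P$ of integer order $m$ satisfying $(\Psi)$. Even here a contraction argument is not available, since $P$ may lose more than one derivative. A fully nonlinear real example is $\partial_{x_1}u+\sigma(x)(\w Du)^3$, where $\sigma$ is any smooth function that does not pass from positive to negative values as $x_1$ increases. Its characteristic set depends on $u$.

\begin{cor}\label{formal}
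Assume \eqref{pt} and {\rm(i)}. If $g\in C^\infty$ and $F(u_0)-g$ vanishes to infinite order at $x_0$, then \eqref{eq} has a $C^\infty$ solution near $x_0$.
\end{cor}

For a differential equation of principal type, every $m$-jet that satisfies the equation at $x_0$ extends to such a formal solution $u_0$, because there is a noncharacteristic direction. Smooth solutions therefore exist if the linearizations satisfy $(P)$ wherever the $m$-jet of $u$ is close to the given one.

One might expect $(\Psi)$ to remain necessary without the bound \eqref{lip}. This is false, even for a holomorphic nonlinearity of order zero.

\begin{thm}\label{example}
Let $P=(\partial_t+it\partial_x)(\partial_t-\partial_x)(\partial_t-2\partial_x)$ on $\br^2$. For every $g\in C^\infty(\br^2)$, the equation $Pu+u^2=g$ has a $C^\infty$ solution near the origin.
\end{thm}

The first factor of $P$ is the Mizohata operator. Thus the linearization $P+2u$ violates $(\Psi)$, and is unsolvable at the origin, for every smooth $u$. We do not characterize the equations that are solvable in this unstable way. Nor do we treat systems, or equations whose linearization is only real linear.

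Theorem~\ref{main} is proved by Nash--Moser iteration. This requires tame estimates of all orders on one ball, and the estimates of \cite{de,ln06} do not give them. The main step is to combine Dencker's multiplier for the normal form $D_t+if^w$ with a Carleman weight, essentially a time integral of $|\nabla f|$. The weight compensates for a shift of the multiplier, and its semiconvexity controls the new commutator. The result is one inequality on dyadic frequency shells whose remainder gains a power of the frequency. All the tame estimates follow from it. The weight is related to the one used by Strauss and Treves \cite{st} for uniqueness for vector fields.

Section~\ref{iter} reduces Theorem~\ref{main} to the tame estimate, and Section~\ref{tame} derives that estimate from the dyadic inequality. Section~\ref{normal} reduces the dyadic inequality to the normal form. The weight is constructed in Section~\ref{weight}, and the lower bound which completes the proof is established in Section~\ref{lower}. Section~\ref{counter}, which is independent of the others, contains the proof of Theorem~\ref{example}.

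\section{Reduction to the tame estimate}\label{iter}

We assume \eqref{pt} from now on, and put $d=m+n+4$.

\begin{prop}\label{tameprop}
If {\rm(i)} holds, then there are a ball $V$ centered at $x_0$, $s_0\ge n+d$ and $\ve_0>0$ with the following property. If $S>n$, $u\in H^\infty$, $\mn{u-u_0}_{(s_0)}<\ve_0$ and $g\in C^\infty(\ol V)$, then $P_uv=g$ in $V$ for some $v$ with
\[
\mn v_{(n-d)}\le C_S|g|_n,\qquad
\mn v_{(S-d)}\le C_S\big(|g|_S+(1+\mn u_{(S+d)})|g|_n\big).
\]
\end{prop}

The solution may depend on $S$, but $V$, $s_0$ and $\ve_0$ do not. No continuity of $v$ with respect to $u$ is asserted. The iteration below is the standard one (compare \cite{sr}), except that $S$ increases along the way.

\begin{proof}[Proof of Theorem~\ref{main}]
Assume (ii), and apply it to $g=F(u_1)+\tau g_1$ with $s=n+m$. If $u_\tau$ is the solution, then $(u_\tau-u_1)/\tau$ is bounded in $H^s$ as $\tau\to0$. A weak limit point solves $P_{u_1}v=g_1$ in $V$. Since $g_1\in C^\infty(\ol V)$ is arbitrary, \cite[Corollary~26.4.8]{ho} gives (i). In the real case one treats real and imaginary parts separately.

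Now assume (i). Let $\mn{u_1-u_0}_{(s_0)}<\ve_0$ and $s\ge s_0$. We use parameters $K\ge K_0=s+9d$ and $S=n+8d+2K$, and let $l$ be the value of $S$ for $K=K_0$. Put
\[
\eta=|g-F(u_1)|_l,\qquad\theta_{k+1}=\theta_k^{3/2},\qquad\eta_0=\eta\theta_0^{K_0},
\]
where $\theta_0\ge2$ is chosen below. We may assume $0<\eta_0\le1$.

Start with $w_0=0$ and $K=K_0$. Given $w_k$, let $e_k=g-F(u_1+w_k)$ and solve $P_{u_1+w_k}v_k=e_k$ by Proposition~\ref{tameprop}. Put $w_{k+1}=w_k+\Pi_{\theta_k}v_k$, where $\Pi_\theta$ is the Fourier projection on $\w\xi\le\theta$. We prove by induction that
\begin{equation}\label{ind}
\eta+\mn{w_k}_{(S+d)}\le\eta\theta_k^{5d},\qquad|e_k|_n\le\eta_0\theta_k^{-K}.
\end{equation}
This is clear for $k=0$. If it holds for $k$, then $|e_k|_n\le\eta$, and Moser's inequality for composite functions gives $|e_k|_S\le C\eta\theta_k^{5d}$. Hence
\[
\mn{v_k}_{(n-d)}\le C\eta_0\theta_k^{-K},\qquad\mn{v_k}_{(S-d)}\le C\eta\theta_k^{5d}.
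\]
Since $H^n$ is an algebra, Taylor's formula gives
\[
|e_{k+1}|_n\le C\mn{(1-\Pi_{\theta_k})v_k}_{(n+m)}+C\mn{\Pi_{\theta_k}v_k}_{(n+m)}^2\le C\eta_0\theta_k^{4d-2K}.
\]
We also have $\eta+\mn{w_{k+1}}_{(S+d)}\le C\eta\theta_k^{7d}$. As $K\ge9d$ and $d\ge5$, this is \eqref{ind} for $k+1$ with an extra factor $C\theta_k^{-5/2}$ on the right. Replacing $K$ by $K+1$ and $S$ by $S+2$ costs at most a factor $\theta_k^2$, because $w_{k+1}=\Pi_{\theta_k}w_{k+1}$. So if $\theta_k\ge C^2$, then \eqref{ind} holds for $k+1$ with either value of $K$.

The constant $C=C(K)$ depends on $g$ only through $|g-F(u_1)|_S/\eta$, which equals $1$ when $K=K_0$. Choose $\theta_0\ge C(K_0)^2$, and raise $K$ by one whenever $\theta_{k+1}\ge C(K+1)^2$. Then $K\to\infty$, and
\[
\mn{w_{k+1}-w_k}_{(\sigma)}\le\eta_0\theta_k^{\sigma+d-K},\qquad\sigma\ge0.
\]
For $\sigma=s$ the sum of these bounds is at most $\eta_0$. Thus the iterates stay in the set where Proposition~\ref{tameprop} applies if $\eta$ is small. They converge in $H^\infty$ to a solution satisfying \eqref{lip}.
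\end{proof}

Corollary~\ref{formal} follows by applying (ii) to $F(u_0)+\zeta((x-x_0)/r)(g-F(u_0))$, where $\zeta\in C_0^\infty$ equals $1$ near $0$. This function tends to $F(u_0)$ in $C^\infty$ as $r\to0$.

\section{The Tame Estimate}\label{tame}

Let $1=\sum_{j\ge0}\Delta_j$ be a Littlewood--Paley decomposition, with $\Delta_j=\chi(2^{-j}D)$ for $j\ge1$ and $\chi$ supported where $1/2\le|\xi|\le2$. Put $\wt\Delta_j=\sum_{|i-j|\le2}\Delta_i$, and let $V_r$ be the ball with center $x_0$ and radius $r$.

\begin{prop}\label{bandprop}
If {\rm(i)} holds, then there are $r>0$, $C$ and a neighborhood of $u_0$ in $H^\infty$ such that
\begin{equation}\label{band}
\mn{\Delta_j\phi}\le C2^{(2-m)j}\mn{\wt\Delta_jP_u^*\phi}+C2^{-j/8}\mn\phi
\end{equation}
for all $u$ in this neighborhood, $j\ge0$ and $\phi\in C_0^\infty(V_r)$.
\end{prop}

Such a neighborhood restricts only finitely many derivatives of $u$. As in the paradifferential calculus \cite{bo}, the higher derivatives will enter only through interactions between distant shells.

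\begin{proof}[Proof of Proposition~\ref{tameprop}]
Choose $s_0\ge n+d$ and $\ve_0$ so that \eqref{band} holds when $\mn{u-u_0}_{(s_0)}<\ve_0$. We apply the linear theorem \cite[Theorem~1.2.2]{ln06} to the fixed operator $P_{u_0}$, together with the open mapping theorem. After shrinking $r$, every $e\in H^{n+3}$ can then be written
\begin{equation}\label{base}
e=P_{u_0}v'\quad\text{in }V_r,\qquad\mn{v'}_{(n+m+1)}\le C\mn e_{(n+3)}.
\end{equation}
Let $V=V_{r/2}$, and let $\zeta\in C_0^\infty(V_r)$ equal $1$ near $\ol V$. Constants without a subscript will be independent of $S$.

Let $\phi\in C_0^\infty(V)$, $a_j=\mn{\Delta_j\phi}$ and $\phi_j=\sum_{|i-j|\le5}\Delta_i\phi$. The supports of $\phi$ and $1-\zeta$ are disjoint, so $\mn{(1-\zeta)\phi_j}\le C_s2^{-sj}\mn\phi_{(-s)}$ for every $s\ge0$. By Moser's inequality, the full symbol $\sigma_u$ of $P_u$ satisfies
\[
\mn{\sigma_u(\cdot,\xi)}_{(s)}\le C_s\w\xi^m(1+\mn u_{(s+m)}).
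\]
Computing Hilbert--Schmidt norms on the Fourier side, we find that $\mn{\wt\Delta_jP_u^*}\le C2^{(m+n)j}$ and
\[
\mn{\wt\Delta_jP_u^*\Delta_i\phi}\le C_s(1+\mn u_{(s+m)})2^{(m+n)j-s\max(i,j)}a_i,\qquad|i-j|>5.
\]
Put $b_j=2^{(2-m)j}\mn{\wt\Delta_jP_u^*\phi}$. Applying \eqref{band} to $\zeta\phi_j$ gives, for every $s\ge0$,
\begin{equation}\label{seq}
a_j\le Cb_j+C2^{-j/8}\sum_{|i-j|\le5}a_i+C_s(1+\mn u_{(s+d-2)})\sum_i2^{-s\max(i,j)}a_i.
\end{equation}

We introduce the weights
\begin{equation}\label{theta}
W_j=2^{nj}\max(1,2^j/\theta)^{S-n},\qquad\theta^{S-n}\ge C'_S(1+\mn u_{(S+d)}),
\end{equation}
where $C_S'$ is large, and put $X=\mn{(a_j/W_j)}_{\ell^2}$. If $|i-j|\le5$, then $W_i/W_j\le2^{5n}$ when $2^{j+5}\le\theta$, and $W_i/W_j\le2^{5S}\le2^{j/16}$ otherwise. The estimates leading to the last sum in \eqref{seq} hold term by term, so we may choose $s$ separately in each term. We take $s=n+2$ when $2^{\max(i,j)}\le\theta$ and $s=S+2$ otherwise. By \eqref{theta}, each term is then at most $C2^{-2\max(i,j)}X$. Thus
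\[
a_j/W_j\le Cb_j/W_j+C2^{-j/16}X.
\]
Taking the $\ell^2$ norm over $j\ge j_0$, with $j_0$ large and independent of $S$, we obtain
\begin{equation}\label{dual}
X\le C\mn{(b_j/W_j)}_{\ell^2}+C\sum_{j<j_0}a_j.
\end{equation}

Extend $g$ to $\br^n$ by an extension operator that is bounded in all $H^s$, $s\ge0$. Put
\[
[g]=\mn{(W_j\mn{\wt\Delta_jg})}_{\ell^2}\le C\mn g_{(n)}+C_S\theta^{n-S}\mn g_{(S)},
\]
so that $|\w{g,\phi}|\le[g]X$. By \eqref{dual} and the Hahn--Banach theorem we have $g=P_uv+e$ in $V$. Here $\hat e$ is supported where $|\xi|\le2^{j_0}$, $\mn e\le C[g]$, and
\begin{equation}\label{twonorm}
\mn v_{(n+m-2)}+\theta^{n-S}\mn v_{(S+m-2)}\le C_S[g].
\end{equation}

To remove $e$, take $v'$ from \eqref{base} and add $\Pi_Rv'$ to $v$. For fixed $R$ this preserves \eqref{twonorm}. The new error in $V$ is
\[
e'=\zeta(e-P_u\Pi_Rv')=\zeta P_{u_0}(1-\Pi_R)v'+\zeta(P_{u_0}-P_u)\Pi_Rv'.
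\]
The two expressions give
\[
\mn{e'}_{(S)}\le C_{S,R}(1+\mn u_{(S+m)})[g],\qquad\mn{e'}_{(n)}\le C(R^{-1}+\ve_0)[g].
\]
Choose $R$ large and $\ve_0$ small, independently of $S$, and then choose $C'_S$ large. We obtain $[e']\le[g]/2$. Repeating the construction and summing gives an exact solution satisfying \eqref{twonorm}. The choice
\[
\theta^{S-n}=C'_S(1+\mn u_{(S+d)})+\mn g_{(S)}/\mn g_{(n)}
\]
yields both estimates in the proposition. In the real case we replace $v$ by $\re v$.
\end{proof}

\section{Reduction to the normal form}\label{normal}

In this section $a^w$ denotes the semiclassical Weyl quantization with parameter $0<h\le1$. We write $x=(t,y)$ and $w=(y,\eta)\in T^*\br^{n-1}$. The normal form of the adjoint is
\[
L=\partial_t-h^{-1}f^w-f_0^w,
\]
where $f_0(t,w)$ is complex valued, and $f(t,w)$ is real valued and satisfies
\begin{equation}\label{psibar}
f(s,w)>0,\quad s<t\implies f(t,w)\ge0.
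\end{equation}

\begin{prop}\label{model}
Let $f$ and $f_0$ lie in a bounded subset of $C_b^\infty$, and assume \eqref{psibar}. Let $\psi,\psi_1\in C_0^\infty(T^*\br^{n-1})$, with $\psi_1=1$ near $\supp\psi$. There are $T>0$ and $C$, depending only on the bounded set and the cutoffs, such that
\begin{equation}\label{modelest}
\mn{\psi^wu}\le Ch^{-7/8}\mn{\psi_1^wLu}+Ch^{1/8}\mn u
\end{equation}
for $u\in\mathcal S(\br^n)$ supported where $|t|<T$.
\end{prop}

\begin{proof}[Proof of Proposition~\ref{bandprop}]
If the proposition fails, there are $u_k\to u_0$ in $H^\infty$ for which \eqref{band} fails with $r=1/k$ and $C=k$. It therefore suffices to prove \eqref{band} uniformly along a subsequence of any sequence converging to $u_0$. A sufficiently fast subsequence lies on a smooth curve through $u_0$, with parameter tending to $0$, see \cite[2.8]{km}. We treat this parameter as an extra variable in the preparation theorem below. All symbols are then bounded in $C^\infty$, on neighborhoods independent of $k$.

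Let $x_0=0$, $h=2^{-j}$ and $\mn\phi=1$. Only small $h$ need be considered. On compact subsets of $\xi\ne0$, the operator $Q=h^mP_{u_k}^*$ has symbol $\ol p+hq+O(h^2)$, where $p=p_{u_k}$. Put $\mathcal E=\mn{\wt\Delta_jQ\phi}$. By a partition of unity it suffices to show that
\begin{equation}\label{micro}
\mn{a^w\phi}\le C(h^{-2}\mathcal E+h^{1/8})
\end{equation}
when $r$ is small and $a$ is supported near a given point $(0,\xi_0)$ with $\xi_0\in\supp\chi$. If $p_{u_0}\ne0$ on $\supp a$, a parametrix gives the better estimate
\begin{equation}\label{ell}
\mn{a^w\phi}\le C(\mathcal E+h^2).
\end{equation}

Let $p_{u_0}(0,\xi_0)=0$. By \eqref{pt} we can choose linear coordinates with $\xi_0=(\tau_0,\eta_0)$ and $\partial_\tau p_{u_0}(0,\xi_0)\ne0$. The Malgrange preparation and division theorems \cite[Theorems~7.5.5 and~7.5.6]{ho} give $e_0\ne0$ and $e_1$ such that $(e_0+he_1)^wQ$ is microlocally equal to
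\[
Q_1=hD_t+\lambda^w+h\lambda_1^w
\]
near $(0,\xi_0)$, modulo $O(h^2)$. Here $\lambda$ and $\lambda_1$ depend only on $(t,w)$, and we cut them off to have compact support.

Let $U(t)$ be the unitary solution of $hD_tU+(\re\lambda)^wU=0$ with $U(0)=I$, and let $\kappa_t$ be the corresponding Hamilton flow. Egorov's theorem for the Weyl quantization gives
\[
U^*Q_1U=-ihL+O(h^2),\qquad f=(\im\lambda)\circ\kappa_t,\quad f_0=-i\lambda_1\circ\kappa_t.
\]
The $t$-lines correspond to the oriented null bicharacteristics of $\re(\ol e_0p)$, along which $\im(\ol e_0p)=-f$. Thus $(\Psi)$ gives \eqref{psibar} for small times and $w$ near $w_0=(0,\eta_0)$. After multiplying $f$ by nonnegative cutoffs, equal to $1$ near this point, we have \eqref{psibar} everywhere.

Take $\psi_0(\tau)$ with small support and equal to $1$ near $\tau_0$. Take $\psi=1$ near $w_0$. Choose $\supp\psi_1$ and $T$ so small that $\tau+\lambda$ is bounded away from zero when $\tau\in\supp\psi_0'$, $w\in\kappa_t(\supp\psi_1)$ and $|t|\le T$. For $r<T$, let $\zeta\in C_0^\infty(]{-T},T[)$ equal $1$ near $[-r,r]$, and put
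\[
u=U^*\zeta(t)\psi_0(hD_t)\phi.
\]
In $h\psi_1^wLu$ we commute $Q_1$ past the two cutoffs. The commutator with $\zeta$ contributes $O(h^\infty)$, by the support of $\phi$. The commutator with $\psi_0(hD_t)$ is microlocalized where \eqref{ell} applies. The remaining term is microlocalized where $Q_1=(e_0+he_1)^wQ+O(h^2)$. Hence
\[
h\mn{\psi_1^wLu}\le C(\mathcal E+h^2),
\]
and \eqref{modelest} gives $\mn{\psi^wu}\le C(h^{-2}\mathcal E+h^{1/8})$. The principal symbol of $U\psi^wU^*\zeta\psi_0(hD_t)$ equals $1$ near $(0,\xi_0)$, so \eqref{micro} follows.
\end{proof}

\section{The Weight function}\label{weight}

We now dilate $w$ by $h^{-1/2}$ and use the ordinary Weyl quantization. From here on $f$ denotes $h^{-1}f(t,h^{1/2}w)$, and the other symbols are dilated without a factor. If $g^\sharp$ is the Euclidean metric, then $f\in S(h^{-1},hg^\sharp)$, the symbols $f_0,\psi,\psi_1$ are in $S(1,hg^\sharp)$, and $L=\partial_t-f^w-f_0^w$. Primes denote derivatives in $w$. We abbreviate $S(\nu,g^\sharp)$ to $S(\nu)$, and we may assume that $h$ is small.

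Taylor's formula applied to the composition $a_1^wa_2^w=(a_1\#a_2)^w$ gives, for weights $\nu_1,\nu_2$,
\begin{equation}\label{calc}
\begin{aligned}
a_j'\in S(\nu_j)&\implies a_1\#a_2-a_1a_2\in S(\nu_1\nu_2),\\
a_j''\in S(\nu_j)&\implies a_1\#a_2-a_1a_2-\tfrac1{2i}\{a_1,a_2\}\in S(\nu_1\nu_2).
\end{aligned}
\end{equation}
This also holds for symbols with values in $\ell^2$ or $\mathcal L(\ell^2)$, see \cite[Sections~18.5--18.6]{ho}. The operator $a^{Wick}$ has as its Weyl symbol the convolution of $a$ with the normalized Gaussian $\pi^{1-n}e^{-|w|^2}$. It is nonnegative if $a\ge0$.

We need the following facts about Dencker's multiplier. Here $\w\delta=1+|\delta|$.

\begin{prop}[Dencker]\label{facts}
Let $0<T\le1$. For $|t|<T$ there are real functions $\delta,\varrho$ and positive weights $H,M,\mu$ for $g^\sharp$ with the properties below. All constants depend only on the seminorms of $f$.
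\begin{enumerate}
\item[(a)] $|\delta|=\min(\operatorname{dist}(w,X_t),h^{-1/2})$, where $X_t$ is a closed set on which $f(t,\cdot)=0$. Moreover, $\delta$ has Lipschitz constant $1$ in $w$, and $\delta f\ge0$.
\item[(b)] $G=Hg^\sharp$ is $\sigma$ temperate, $M$ is a weight for $G$, and $f\in S(M,G)$. We have $ch\le H\le\w\delta^{-2}$ and $h^{1/2}H^{-3/2}\le M\le CH^{-1}$.
\item[(c)] $cMH^{3/2}\w\delta\le\mu\le H^{1/2}\w\delta$. If $a\in S(\mu)$, then $|\w{a^wv,v}|\le C\w{\mu^{Wick}v,v}$, with $C$ also depending on the seminorms of $a$.
\item[(d)] $T\partial_t(\delta+\varrho)\ge c\mu$ in the sense of distributions. For almost every $t$, the Weyl symbols $\delta_1$ and $\varrho_1$ of $\delta^{Wick}$ and $\varrho^{Wick}$ satisfy $|\delta_1-\delta|\le C$, $\delta_1'\in S(1)$ and $\varrho_1\in S(\mu)$.
\item[(e)] There is $\kappa>0$ such that, if $H^{1/2}\w\delta\le\kappa$ at a point, then the following holds in a $G$ ball of fixed radius about that point:
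\begin{gather*}
\delta\in S(H^{-1/2},G),\qquad\delta_1-\delta\in S(H^{1/2},G),\qquad f=\alpha\delta,\\
\alpha\in S(MH^{1/2},G),\qquad\alpha\approx|f'|\approx MH^{1/2}.
\end{gather*}
\end{enumerate}
\end{prop}

These are the results of \cite{de} applied to $f(Tt,w)$. The functions $\delta,\varrho,H,\mu$ are called $\delta_0,\varrho_0,H_1,m_1$ there. Part (a) is Definition~4.3 and Remark~4.4, and (b) is Propositions~4.8 and~4.11. Part (c) is (6.4) and Propositions~6.3, 6.5 and~7.4. Parts (d) and (e) are Propositions~4.10, 4.11, 8.1 and~8.7. Note that (b) and (c) give
\begin{equation}\label{mulow}
ch^{1/2}\w\delta\le\mu\le1.
\end{equation}

Dencker's multiplier is $b^w$, where $b=\delta_1+\varrho_1\in S(\w\delta)$. Adding a constant $\ell$ to $b$ moves its zero set a distance $\ell$ in the normal direction. Adding $\ell|f'|$ to $f$ moves the zero set of $f$ in the same way. We use the following smooth convex substitute for $\ell|f'|$:
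\begin{equation}\label{gamma}
\gamma=\Gamma(\ell f'),\qquad\Gamma(z)=\sqrt{1+|z|^2}-1.
\end{equation}
Put $\Lambda=\log(1/h)$. The next proposition is proved in Section~\ref{lower}.

\begin{prop}\label{lowerprop}
If $0\le\ell\le\Lambda h^{1/2}$, then for almost every $t$
\[
\re\,(b+\ell)^w(f+\gamma)^w\ge-C(\mu^{Wick}+\ell),
\]
where $C$ depends only on the seminorms of $f$.
\end{prop}

\begin{proof}[Proof of Proposition~\ref{model}]
Let $\varphi_0\in S(1,hg^\sharp)$ be the dilation of a fixed smooth function, with $\varphi_0\le0$, $\varphi_0=0$ on $\supp\psi$, and $\varphi_0=-1$ near $\supp(1-\psi_1)$. For $|t|\le T$ let
\[
\ell(t)=\frac{t+T}{2T}\Lambda h^{1/2},\qquad
\varphi=\Lambda\varphi_0+\int_{-T}^t(\gamma-\re f_0)\,ds,
\]
with $\gamma$ given by \eqref{gamma}. The constants below are independent of $T$.

The function $\Gamma$ is convex, $|\Gamma'|\le1$, and its higher derivatives are bounded. Since $f^{(k)}=O(h^{k/2-1})$, it follows that $0\le\gamma\le C\Lambda$ and
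\begin{equation}\label{phi}
|\varphi^{(k)}|\le C_k\Lambda^kh^{k/2}\quad(k\ge1),\qquad\varphi''\ge-C\Lambda h.
\end{equation}
Convexity is what gives only one power of $\Lambda$ in the last inequality.

Put $\rho=\{f,\varphi\}+\im f_0$ and $L_\varphi=\partial_t-(f+\gamma+i\rho)^w$. We claim that for small $T$
\begin{equation}\label{carleman}
\mn v\le Ch^{-3/4}\mn{L_\varphi v}
\end{equation}
if $v\in\mathcal S$ is supported where $|t|<T$. We use the multiplier $B^w$ with $B=b+\ell$. By (d),
\begin{equation}\label{gain}
\partial_tB^w\ge cT^{-1}(\mu^{Wick}+\Lambda h^{1/2}).
\end{equation}

We next estimate $2\re(iB^w\rho^w)=i[b^w,\rho^w]$. We have $\rho^{(k)}=O(\Lambda^{k+1}h^{k/2})$. By \eqref{calc}, (d) and \eqref{mulow}, the commutator therefore equals $\{\delta_1,\rho\}^w$ modulo $\op S(\mu)$. The Gaussian average of $\{\delta,\rho\}$ differs from $\{\delta_1,\rho\}$ by a symbol in $S(h^{3/4})$, since $|\delta'|\le1$ and $\rho''\in S(h^{3/4})$. Hence
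\begin{equation}\label{comm}
i[b^w,\rho^w]\ge\{\delta,\rho\}^{Wick}-C\mu^{Wick}.
\end{equation}

Almost everywhere in the sets where $\delta=0$ or $|\delta|=h^{-1/2}$ we have $\delta'=0$. Let $w$ be any other point where $\delta$ is differentiable, and let $z\in X_t$ be a nearest point. In the ball about $w$ of radius $|\delta(w)|$ we have $\delta(w)f\ge0$, while $f(z)=0$. Therefore $f'(z)=|f'(z)|\delta'(w)$, and
\[
f'(w)=|f'(z)|\,\delta'(w)+O(|\delta(w)|).
\]
Let $J$ be the symplectic matrix. Since $|f'|\le Ch^{-1/2}$, we obtain from \eqref{phi} that
\begin{align*}
\{\delta,\{f,\varphi\}\}&=\varphi''(J\delta',Jf')+O(|f''||\varphi'|)\\
&\ge-C\Lambda h^{1/2}-C\Lambda^2h|\delta|\ge-C(\Lambda h^{1/2}+\mu).
\end{align*}
The term $\{\delta,\im f_0\}$ is $O(h^{1/2})$. Combining this with \eqref{gain}, \eqref{comm} and Proposition~\ref{lowerprop}, we find for small $T$ that
\[
\partial_tB^w+2\re B^w(f+\gamma+i\rho)^w\ge\mu^{Wick}.
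\]
Integration of $\partial_t\w{B^wv,v}$, justified in \cite[Proposition~3.2]{de}, gives
\[
\w{\mu^{Wick}v,v}\le2\mn{L_\varphi v}\mn{B^wv}.
\]
By \eqref{mulow} we have $\w\delta^2\le Ch^{-1}\mu$, so (c) gives $\mn{B^wv}^2\le Ch^{-1}\w{\mu^{Wick}v,v}$. Thus
\[
ch^{1/2}\mn v^2\le\w{\mu^{Wick}v,v}\le Ch^{-1}\mn{L_\varphi v}^2,
\]
which is \eqref{carleman}.

Finally, let $E=e^\varphi$. Then $E\le Ch^{-CT}$ everywhere, $E\le Ch^{1-CT}$ near $\supp(1-\psi_1)$, and $E\ge c$ on $\supp\psi$. Each derivative of $E$ contributes a factor $O(\Lambda h^{1/2})$. Decrease $T$ so that $CT\le1/16$. Since $\partial_tE+i\{f,E\}=(\gamma+i\rho-f_0)E$, the calculus gives, in operator norm,
\begin{gather*}
E^w=O(h^{-1/8}),\qquad L_\varphi E^w=E^wL+O(h^{7/8}),\\
E^w[L,\psi_1^w]=O(h^{7/8}),\qquad\psi^w=(\psi/E)^wE^w\psi_1^w+O(h^{7/8}).
\end{gather*}
The operator $(\psi/E)^w$ is uniformly bounded. Applying \eqref{carleman} to $v=E^w\psi_1^wu$ now proves \eqref{modelest}.
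\end{proof}

\section{The Lower Bounds}\label{lower}

We localize with respect to $G$, following \cite[Section~9]{de}. The new difficulty is that $\ell$ may be much larger than $H^{1/2}$. It must then be cancelled by $\gamma$ near the sign changes.

\begin{proof}[Proof of Proposition~\ref{lowerprop}]
Fix $t$, and put $a=f+\gamma$, $B=b+\ell$ and $A=Ba$. By (c) we may disregard operators in $\op S(\mu+\ell)$, since $S(\mu+\ell)=S(\mu)+S(\ell)$.

We have $\ell f'\in S(\ell MH^{1/2},G)$ and $\ell MH^{1/2}\le C\Lambda$. The chain rule gives
\begin{equation}\label{gder}
|\gamma^{(j)}|\le C_j\Lambda^j\ell MH^{(j+1)/2},\qquad j\ge0.
\end{equation}
As $\Lambda^j\ell$ is bounded for each $j$, we have $a\in S(M,G)$ uniformly. Also $B'\in S(1)$ and $B''\in S(H^{1/2}\w\delta)$. The latter follows from (d) where $H^{1/2}\w\delta>\kappa$, and from (c)--(e) elsewhere. Consequently
\[
A\in S(M\w\delta),\qquad A'\in S(M),\qquad A''\in S(MH^{1/2}\w\delta),
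\]
and \eqref{calc} gives $\re B^wa^w\cong A^w$ modulo $\op S(MH^{3/2}\w\delta)\subset\op S(\mu)$.

Cover phase space by $G$ balls $\omega_k$ of small fixed radius and bounded overlap. Take real cutoffs $\chi_k,\Psi_k,\wt\Psi_k$, bounded in $S(1,G)$ and supported in $\omega_k$, each equal to $1$ on the support of the preceding one, with $\sum\chi_k^2=1$. Apply \eqref{calc} to the vector $(\chi_k)$ and the diagonal matrix $(\Psi_k^2A)$. The first order terms cancel and the remainders lie in $S(MH^{3/2}\w\delta)$, so
\[
A^w\cong\sum_k\chi_k^w(\Psi_k^2A)^w\chi_k^w\quad\text{modulo }\op S(\mu).
\]
It is therefore enough to prove that
\begin{equation}\label{local}
(\Psi_k^2A)^w\ge R_k^w-c_k,
\end{equation}
where $R_k$ is bounded in $S(\mu+\ell)$ and the constant $c_k\ge0$ is $O(\mu+\ell)$ in $\omega_k$. Indeed, the vector $(c_k^{1/2}\chi_k)$ is then in $S((\mu+\ell)^{1/2})$.

Let $H_k$ and $M_k$ be the values at the center of $\omega_k$. If $H_k$ is bounded below, then $\Psi_k^2A\in S(\mu)$. So we may assume that $H_k$ is as small as we wish. There are two cases.

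\emph{First case: $H^{1/2}\w\delta>\kappa$ at the center.} For one choice of $\sigma=\pm1$ we then have $\sigma\delta\ge cH_k^{-1/2}$ and $\sigma f\ge0$ in the doubled ball. By (c), $M_kH_k\le C\mu$ there. The inequality for nonnegative functions \cite[Lemma~7.7.2]{ho} gives $|f'|^2\le CM_kH_k|f|\le C|f|$ in $\omega_k$. Hence $\gamma\le\ell^2|f'|^2\le|f|$, so $a_k=\sigma\Psi_k^2a\ge0$. The Fefferman--Phong inequality \cite[Lemma~18.6.10]{ho} gives
\[
a_k^w\ge-CM_kH_k^2.
\]

Extend $\sigma B$ from $\supp\Psi_k$ to a symbol $B_k\approx H_k^{-1/2}$ with $B_k'\in S(1)$. Since $B_k^w-B_k^{Wick}$ is bounded, the operator $Y=(B_k^w)^{1/2}$ satisfies $cH_k^{-1/4}\le Y\le CH_k^{-1/4}$. We use a commutator argument from \cite{nt}. The identity
\[
[Y,Z]=\int_0^\infty e^{-sY}[Y^2,Z]e^{-sY}\,ds,
\]
applied twice, gives with \eqref{calc} that
\[
\mn{[Y,[Y,a_k^w]]}\le CH_k^{1/2}\mn{[B_k^w,[B_k^w,a_k^w]]}\le CM_kH_k.
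\]
Therefore
\[
\re B_k^wa_k^w=Ya_k^wY+\tfrac12[Y,[Y,a_k^w]]\ge-CM_kH_k.
\]
The left side is $(\Psi_k^2A)^w+O(M_kH_k)$, which proves \eqref{local}.

\emph{Second case: {\rm(e)} holds in $\omega_k$.} Put $\alpha_k=M_kH_k^{1/2}\approx\alpha$, and write
\[
a=\alpha\wt\delta,\qquad\wt\delta=\delta+\gamma/\alpha,\qquad B=\wt\delta+e.
\]
Then $\wt\delta\in S(H^{-1/2},G)$, $\wt\delta-\delta=O(\ell)$, and
\[
e=(\delta_1-\delta)+\varrho_1+(\ell-\gamma/\alpha).
\]
By \eqref{gder}, all derivatives of positive order of $\ell-\gamma/\alpha$ are $O(H^{1/2})$. To bound its value, note that $0\le\ell|f'|-\gamma\le\min(1,\ell|f'|)$. Moreover $f'=\alpha\delta'+\alpha'\delta$ and $|\delta'|=1$, so $|f'|/\alpha=1+O(H^{1/2}|\delta|)$. Thus, in $\omega_k$,
\begin{equation}\label{esym}
e\in S\big(H^{1/2}\w\delta+\min(\ell,\alpha_k^{-1})\big)\subset S(\ve_k\w\delta),
\end{equation}
where $\ve_k=H_k^{1/2}+\min(\ell,\alpha_k^{-1})$. This number is small, and
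\begin{equation}\label{cancel}
\alpha_k\ve_k^2\le2(M_kH_k^{3/2}+\ell)\le C(\mu+\ell)\quad\text{in }\omega_k.
\end{equation}

Put $a_1=\Psi_k\alpha^{1/2}\wt\delta$ and $a_2=\Psi_k\alpha^{1/2}e$, so that $\Psi_k^2A=a_1^2+a_1a_2$. We have $a_1''\in S(M^{1/2}H^{3/4})$ and $a_2\in S(M^{1/2}H^{1/4}(H^{1/2}\w\delta+\ell))$. Since $MH\le C$, \eqref{calc} gives
\[
(\Psi_k^2A)^w\cong a_1^wa_1^w+\re a_1^wa_2^w\quad\text{modulo }\op S(\mu+\ell).
\]
Let $q=\wt\Psi_ke\wt\delta/(1+\wt\delta^2)$. By \eqref{esym} we have $q\in S(\ve_k)$, so we may assume $\mn{q^w}\le1/2$. Now $a_2=qa_1+a_2/(1+\wt\delta^2)$ and $a_1'\in S(\alpha_k^{1/2})$, which gives
\[
a_2^w=q^wa_1^w+O(\alpha_k^{1/2}\ve_k).
\]
By the Cauchy--Schwarz inequality, $a_1^wa_1^w+\re a_1^wa_2^w\ge-C\alpha_k\ve_k^2$. In view of \eqref{cancel} this proves \eqref{local}. The proofs of the proposition and of Theorem~\ref{main} are complete.
\end{proof}

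\section{A Counterexample}\label{counter}

In this section the notation starts afresh. Let $L=\partial_t+it\partial_x$ and $X_c=\partial_t-c\partial_x$, so that $P=LX_1X_2$. The obstruction to solving $Lw=g$ lies in the frequency direction $(\tau,k)=(0,1)$. This is the sum of the directions $(2,2)$ and $(-2,-1)$, which are characteristic for $X_1$ and $X_2$. We shall cancel the obstruction by the product of two solutions of $Pu=0$. The idea of correcting an error by a quadratic interaction of oscillations goes back to Nash \cite{na}.

We take $x$ modulo $2\pi$ and write $u=\sum_ke^{ikx}\int e^{it\tau}\,\hat u_k(d\tau)$, where the $\hat u_k$ are measures. Let
\[
\omega(s)=\prod_{j\ge1}(1+|s|/R_j),\qquad R_j\ge16^j.
\]
The $R_j$ will be chosen last, and no constant depends on them. The function $\omega$ is submultiplicative and grows faster than any power. Differentiating $\log\omega$ shows that
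\begin{equation}\label{om}
\omega(s)\le e^{4s^{1/4}},\qquad|\log\omega(s)-\log\omega(s')|\le|\sqrt s-\sqrt{s'}|,\qquad s,s'\ge0.
\end{equation}
Put $W(\tau,k)=\omega(\tau-k)\omega(\tau-2k)$ and
\[
\mn u_j=\sum_k\int W(\tau,k)(1+|\tau|+|k|)^j\,|\hat u_k|(d\tau),\qquad j=0,1.
\]
These are Banach algebra norms, and $u$ is smooth if $\mn u_0<\infty$. We have
\begin{equation}\label{W}
W(\tau,k)\le CW(\sigma,k)e^{|\tau^2-\sigma^2|/4|k|}\qquad\text{if }\tau\sigma\ge0,\ k\ne0.
\end{equation}
Indeed, if $|\tau|+|\sigma|\ge|k|/2$, the quotient of the weights is at most $\omega(\tau-\sigma)^2\le Ce^{|\tau-\sigma|/8}$. Otherwise its logarithm is at most $C|\tau-\sigma||k|^{-1/2}$, by \eqref{om}.

For a large integer $k_0$, define the obstruction $Kg$ and its norm by
\[
(Kg)_k=\int e^{-\tau^2/2k}\,\hat g_k(d\tau)\quad(k>k_0),\qquad|y|=\sum_{k>k_0}kW(0,k)|y_k|.
\]
From \eqref{W} and the inequality $ke^{-\tau^2/4k}\le C(1+|\tau-ck|)$, $c=1,2$, we get
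\begin{equation}\label{K}
|Kz|\le C\mn z_1,\qquad|K(az)|\le C\mn a_0\mn z_1\quad\text{if }X_ca=0.
\end{equation}
Here we used that multiplication by such an $a$ does not change $\tau-ck$. If $X_1a=0$, the spectrum of $a$ lies where $\tau=k$, so
\begin{equation}\label{Ka}
|Ka|\le\delta\mn a_0,\qquad\delta=\sup_{k>k_0}kW(0,k)e^{-k/2}.
\end{equation}
Note that $\delta\to0$ as $k_0\to\infty$.

\begin{lem}\label{inverse}
There is a linear operator $E$ such that $\mn{Eg}_1\le C(k_0)\mn g_0$, and $PEg=g$ near $t=0$ whenever $Kg=0$.
\end{lem}

\begin{proof}
The equation $Lw=g$ means that $k\partial_\tau\hat w_k-\tau\hat w_k=i\hat g_k$. For $k<0$ and for $k>k_0$ put
\[
\hat w_k(\tau)=\frac ik\int_{\tau_*}^\tau e^{(\tau^2-\sigma^2)/2k}\,\hat g_k(d\sigma).
\]
If $k<0$ we take $\tau_*=0$, counting an atom at $0$ on one side. If $k>k_0$ we take $\tau_*=\pm\infty$ for $\pm\tau>0$. This gives a solution across $\tau=0$ when $(Kg)_k=0$. In both cases the kernel has modulus $|k|^{-1}e^{-|\tau^2-\sigma^2|/2|k|}$, with $\tau\sigma\ge0$. By \eqref{W} the map is bounded for $\mn\cdot_0$.

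Let $\chi(t)$ be a cutoff of Gevrey class $2$, supported in $]{-1},1[$ and equal to $1$ near $0$. For $0\le k\le k_0$, define the Fourier coefficient of $w$ in $x$ by
\[
w_k(t)=\chi(t)e^{kt^2/2}\int_{t-2}^t\chi(s)e^{-ks^2/2}g_k(s)\,ds.
\]
The functions $\chi e^{\pm kt^2/2}$ have finite norm by \eqref{om}. So $\mn w_0\le C(k_0)\mn g_0$, and $Lw=g$ near $t=0$ if $Kg=0$.

Finally, put
\[
(Eg)_k(t)=\int_0^2\frac{e^{2iks}-e^{iks}}{ik}(\chi w_k)(t-s)\,ds,
\]
where the quotient means $s$ if $k=0$. Then $X_1X_2Eg=w$ near $t=0$. This convolution is a Fourier multiplier of size $O((1+|\tau|+|k|)^{-1})$, which proves the lemma.
\end{proof}

Let $N$ be a large integer, let $k_0\ge100N$, and for $\ve>0$ put
\[
b=\ve\sum_{j\ge1}\frac{e^{-iNj^2(x+2t)}}{j^2\omega(Nj^2)}.
\]
Then $X_2b=0$, $\mn b_0\le2\ve$ and $K(b^2)=0$.

\begin{lem}\label{match}
If $N$ is large enough, there is a linear operator $R$ such that $a=Ry$ satisfies
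\[
X_1a=0,\qquad K(2ab)=y,\qquad\mn a_0\le C|y|/\ve.
\]
The constants $N$ and $C$ are independent of $k_0$ and $\ve$.
\end{lem}

\begin{proof}
For $k>k_0$, let $j=j(k)\ge10$ be an integer nearest to $\sqrt{k/N}$. The numbers $n_k=k+Nj^2$ are strictly increasing. We seek $a$ in the form $\sum_{k>k_0}a_ke^{in_k(x+t)}$, so that $\mn a_0=\sum\omega(n_k)|a_k|$.

The product of term $k$ of $a$ and term $j'$ of $b$ has $x$-frequency $k'=n_k-Nj'^2$ and $t$-frequency $k'-Nj'^2$. If $k'>k_0$, its image under $K$ has norm $\ve|a_k|\beta(j')$, where
\[
\beta(j')=\frac{k'\omega(k')\omega(2k')}{j'^2\omega(Nj'^2)}\,e^{-Q(j')},\qquad Q(j')=\frac{(k'-Nj'^2)^2}{2k'}.
\]
For $j'=j$ we have $k'=k$ and $|k-Nj^2|\le N(j+1/4)$. Hence $Q(j)\le3N/5$, and \eqref{om} gives $\beta(j)\ge c_N\omega(n_k)$.

Let $\nu=|j-j'|\ge1$ and $k'>0$. Then $j'<2j$, $2k'\le5Nj^2$, and
\[
|k'-Nj'^2|\ge2N\nu(j+j')-N(j+1/4)\ge N(\nu+1)j.
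\]
Thus $Q(j')\ge N(\nu+1)^2/5\ge Q(j)+N\nu^2/5$. We also have $k'\le3k$, $j\le(1+\nu)j'$ and $|\sqrt{k'}-\sqrt k|\le4\sqrt N\nu$. By \eqref{om},
\[
\beta(j')/\beta(j)\le\exp(C\sqrt N\nu-N\nu^2/5).
\]
For large $N$ the sum over $j'\ne j$ is at most $1/2$. So the map $a\mapsto K(2ab)$ has the form $(I+Z)D$, where $D$ is diagonal, $\mn{D^{-1}}\le C/\ve$ and $\mn Z\le1/2$. We let $R$ be its inverse.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{example}]
Choose $u_0=c_0t^3+c_1t^3x+c_2t^4$ so that $g_0=g-Pu_0$ and its gradient vanish at the origin. Cut off $u_0$ and $g_0$ to a ball of radius $r$. We still have $Pu_0+g_0=g$ near the origin. With $W$ replaced by $1$, the norms $\mn{u_0}_1$ and $\mn{g_0}_1$ are $O(r)$, by scaling. The Fourier transforms decrease rapidly, so we can choose $R_1,R_2,\dots$ successively so large that inserting $W$ at most doubles these norms. For any given $\ve$ we may thus assume that
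\[
\mn{u_0}_1+\mn{g_0}_1\le\ve^3.
\]

We seek $u=a+b+z$, where $z=u_0+v$ and $X_1a=0$. Since $Pa=Pb=0$, the equation becomes $Pv=\mathcal G$ near the origin, where $\mathcal G=g_0-(a+b+z)^2$. Consider the map
\[
(a,v)\mapsto\big(RK(\mathcal G+2ab),\,E\mathcal G\big)
\]
on the ball of radius $\ve$ for the norm $\max(\mn a_0,\ve^{-1/2}\mn v_1)$. In this ball $\mn z_1\le2\ve^{3/2}$ and $\mn{\mathcal G}_0\le C\ve^2$. Since
\[
\mathcal G+2ab=g_0-a^2-b^2-2(a+b)z-z^2,
\]
the estimates \eqref{K} and \eqref{Ka} give $|K(\mathcal G+2ab)|\le C(\delta\ve^2+\ve^{5/2})$. By Lemmas~\ref{inverse} and~\ref{match}, the image has norm at most $(C\delta+C(k_0)\ve^{1/2})\ve$. The same bilinear estimates bound the Lipschitz constant of the map by $C\delta+C(k_0)\ve^{1/2}$.

Choose first $k_0$ large and then $\ve$ small, so that the map is a contraction of the ball. At its fixed point $K(2ab)=K(\mathcal G+2ab)$, that is, $K\mathcal G=0$. Hence $Pv=PE\mathcal G=\mathcal G$ near $t=0$. Since $\mn u_0<\infty$, the solution is smooth.
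\end{proof}

\end{document}
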